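\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\Fpb{{\overline{\mathbb F}_p}}
\def\cO{{\mathcal O}}
\def\cG{{\mathcal G}}
\def\cY{{\mathcal Y}}
\def\cT{{\mathcal T}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ha}{Ha}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gr}{Gr}

\title[The sharp range of partial weight one modularity]{The sharp range of partial weight one modularity for mod $p$ Hilbert modular forms}
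\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\ge 7$ be unramified in a totally real field $F$, and let $\rho:G_F\to\GL_2(\Fpb)$ be modular and satisfy the Taylor--Wiles condition. Diamond and Sasaki conjectured that $\rho$ arises from a mod $p$ Hilbert modular form of a given weight in the minimal cone exactly when it has local crystalline lifts of that weight. Leaving aside parallel weight one at a place above $p$, we determine the weights for which this is true. They are cut out by an explicit inequality, and the conjecture fails in every weight violating it. We also prove a corrected statement that needs no inequality. The main step is to construct crystalline lifts of large irregular weight by degenerating families of Wach modules.
\end{abstract}

\maketitle

\section{Introduction}
Let $F\neq\Q$ be a totally real field, let $p$ be an odd prime unramified in $F$, and let $\rho:G_F\to\GL_2(\Fpb)$ be irreducible. One calls $\rho$ \emph{geometrically modular} of weight $(k,l)$ if it is attached to a mod $p$ Hilbert eigenform of that weight and of level prime to $p$. Over $\Q$, Edixhoven \cite{Edi} read off the possible weights from a decomposition group at $p$. Diamond and Sasaki \cite[Conjecture 7.3.2]{DS} proposed the following analogue. If $k$ has positive entries and lies in the minimal cone $\Xi_{\min}=\{k: pk_\tau\ge k_{\Fr^{-1}\circ\tau}\text{ for all }\tau\}$, then
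\begin{equation}\label{star}\tag{$*$}
\parbox{0.85\textwidth}{$\rho$ is geometrically modular of weight $(k,l)$ if and only if $\rho_v=\rho|_{G_{F_v}}$ has a crystalline lift of weight $(k_v,l_v)$ for every $v\mid p$.}
\end{equation}

We are mainly concerned with \emph{irregular} weights, where some $k_\tau$ equals $1$. Diamond and Sasaki studied these for inert quadratic fields. For general $F$, Wiersema \cite[Theorem 4.2]{W} proved \eqref{star} for irregular $k$ with all $k_\tau\le p$. Her theorem excludes consecutive entries $(2,1)$, parallel weight one at a place, and ordinary $\rho_v$ at places where $k$ is regular. It also assumes that geometric modularity implies algebraic modularity in regular weights, which S.~Yang \cite{YS} proved in some cases.

More recently, Kansal, Levin and Savitt \cite{KLS} proved the ``only if'' half of \eqref{star} for $p\ge7$ and $1\le k_\tau\le p+1$. They need no Taylor--Wiles condition and they allow parallel weight one. They assume a compatibility in regular weights, of which D.~Yang and S.~Yang have announced a proof when $p$ is inert.

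In this paper we find the exact range in which \eqref{star} holds.

\begin{definition}\label{moderate}
A weight $k$ with positive entries is \emph{moderate} if
\begin{enumerate}
\item[(a)] $k_{\Fr^{-1}\circ\tau}\le pk_\tau+1$ for all $\tau$, and
\item[(b)] whenever $k_\tau=1$ and $k_{\Fr^{-a}\circ\tau}\ge2$ for $1\le a\le m$, we have
\[
\sum_{a=1}^m (k_{\Fr^{-a}\circ\tau}-2)\,p^{-a}<1 .
\]
\end{enumerate}
It is \emph{proper} if there is no $v\mid p$ with $k_v=(1,\dots,1)$.
\end{definition}

All weights with $1\le k_\tau\le p+1$ are moderate. A positive weight in $\Xi_{\min}$ is moderate if it is regular, or if its entries are at most $2p$, or if all residue degrees above $p$ are at most two. We write $k'\le_{\Ha}k$ if $k-k'$ is a sum of weights of partial Hasse invariants.

\begin{hypothesis}\label{hyp}
(i) $\rho$ is modular, $\rho|_{G_{F(\zeta_p)}}$ is irreducible, and if $p=5$ the projective image of this restriction is not $A_5$.

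(ii) If $p\le5$, then for regular weights in $\Xi_{\min}$ geometric modularity of $\rho$ implies algebraic modularity.
\end{hypothesis}

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}, and let $(k,l)$ be a weight with $k$ proper.
\begin{enumerate}
\item If $k$ is moderate, then \eqref{star} holds.
\item In general, $\rho$ is geometrically modular of weight $(k,l)$ if and only if, for every $v\mid p$, $\rho_v$ has a crystalline lift of weight $(k',l_v)$ for some $k'\le_{\Ha}k_v$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{sharp}
Let $K/\Q_p$ be finite and unramified, and let $(k,l)$ be a weight for $K$ such that $k$ is positive, lies in $\Xi_{\min}$ and is not moderate. Then there are a totally real field $F$ with $F_v\cong K$ for all $v\mid p$, and a representation $\rho$ satisfying Hypothesis \ref{hyp}(i), for which \eqref{star} fails in the weight equal to $(k,l)$ at every $v\mid p$.
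\end{theorem}

For example, \eqref{star} fails for $k=(1,p,2p+2)$ in residue degree three. Theorem \ref{main} contains Wiersema's theorem, and for $p\ge7$ it relies on no conjecture. Like her, we do not treat parallel weight one at a place, and we have not removed (ii) for $p=3,5$.

We now describe the proof. We compare both sides of \eqref{star} with the existence of certain lattices, called Wach systems, in the $(\varphi,\Gamma)$-module of $\rho_v$. Their definition uses a mod $p$ Sen operator, in the spirit of \cite{BGK}. The global comparison follows \cite{DS} and \cite{W} in passing between regular and irregular weights. It also uses theta cycle arguments as in \cite{Edi}, and restriction to Goren--Oort strata, which was brought to this problem in \cite{YS} and \cite{KLS}.

The local comparison is the heart of the paper. In an irregular weight, the action of $\Gamma$ can be recovered from Frobenius by a contraction. This reduces the lifting problem to finding the special fibre of a degeneration of $(\PP^1)^d$ in an affine Grassmannian. We find it by comparing equivariant invariants of the two fibres, an idea due to Bartlett \cite{Bar} in a different degeneration.

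\subsection*{Outline of the paper}
Section \ref{sec:forms} collects what we need about Hilbert modular forms. Section \ref{sec:wach} introduces Wach systems, and Section \ref{sec:lifts} lifts them to characteristic zero. Section \ref{sec:global} relates them to geometric modularity. The theorems above are deduced in Section \ref{sec:main}.

\subsection*{Notation}
Our conventions are those of \cite{DS} and \cite{W}. Thus $\Sigma=\coprod_{v\mid p}\Sigma_v$ is the set of embeddings of $F$, and the cyclotomic character has Hodge--Tate weight $-1$. A lift of weight $(k,l)$, where all $k_\tau\ge1$, has Hodge--Tate weights $\{l_\tau,k_\tau+l_\tau-1\}$.

When working at one place we put $K=F_v$, $f=[K:\Q_p]$ and $q=p^f$. We index $\Sigma_v$ by $j\in\Z/f\Z$, with $\tau_j=\Fr\circ\tau_{j+1}$. Let $e_j$ be the standard basis of $\Z^{\Sigma_v}$, and put
\[
\one=\sum_j e_j,\qquad r=k-\one,\qquad h_j=pe_{j+1}-e_j,\qquad \lambda_j(k)=\sum_{a\ge1}k_{j+a}p^{-a}.
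\]
Then $h_j$ is the weight of $\Ha_j$, the $\lambda_j$ form the basis dual to the $h_j$, and $k_j=p\lambda_{j-1}(k)-\lambda_j(k)$. We call $k$ \emph{small} if $1\le k_j\le p+1$ for all $j$. There are three \emph{moves} on weights:
\begin{gather*}
H_j(k,l)=(k+h_j,l),\qquad \Theta_j(k,l)=(k+h_j+2e_j,\,l-e_j),\\
R_j(k,l)=(k+2be_j,\,l-be_j)\quad\text{if }k_j=p+1-b\text{ with }0<b<p.
\end{gather*}
For regular $k$, let $V_{k,l}$ be the representation $\bigotimes_j(\Sym^{k_j-2}\otimes\det^{l_j})\circ\tau_j$ of $\GL_2(\F_q)$.

\section{Mod $p$ Hilbert modular forms, weight shifting and algebraic modularity}\label{sec:forms}

\subsection{Weight shifting operators}
We recall some facts from \cite[Sections 5, 8, 9]{DS} and \cite{D1}. The divisors $Z_\tau$ of the $\Ha_\tau$ are smooth and meet transversally. The operator $\Theta_j$ is a derivation which kills the partial Hasse invariants and multiplies the $m$th $q$-expansion coefficient by $\tau_j(m)$. Modulo $\Ha_j$, it is multiplication by $k_j$ times a nowhere vanishing section on $Z_j$. Comparing $q$-expansions gives $\Theta_j^p=\Ha_j^p\Ha_{j-1}\Theta_{j-1}$ up to a unit. Dividing a non-zero form by as many partial Hasse invariants as possible gives its \emph{minimal weight}, which lies in $\Xi_{\min}$ by \cite{DK1}.

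Twisting by a character \cite[Section 10.3]{DS} reduces any statement about a single $l$ to the case $l=0$. In that case the partial Frobenius at $v$ gives an injective operator $\Phi_v$, which adds $\sum_{j\in\Sigma_v}k_jh_j$ to the weight and multiplies $q$-expansion exponents by $v$. It is pullback along a bijective morphism which preserves $Z_\tau$ for $\tau\notin\Sigma_v$, and it takes $\Ha_j$ to $\Ha_{j+1}^p$.

If $k_v=0$, then $\Phi_v$ is an automorphism of a finite-dimensional space, so all $q$-expansions are constant; this argument is from \cite{DDW}. In $\Xi_{\min}$, one zero entry at $v$ forces $k_v=0$. So a form with non-constant $q$-expansion has positive minimal weight.

\begin{lemma}\label{moves}
The three moves preserve geometric modularity.
\end{lemma}
\begin{proof}
Let $g$ give rise to $\rho$. By \cite[Lemma 10.4.1]{DS} we may assume that $\Theta_jg\ne0$, and then no power of $\Theta_j$ kills $g$. This deals with $H_j$ and $\Theta_j$.

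For $R_j$, put $\vartheta=\Theta_j/\Ha_j$. We must show that $\vartheta^bg$ has no pole along $Z_j$. If it has a pole of order $c\in[1,b]$, then the $j$th weight of $\Ha_j^c\vartheta^bg$ is congruent modulo $p$ to $1+b-c\in[1,b]$. Each of the next $p-b$ applications of $\vartheta$ therefore increases the order of the pole. But $\vartheta^pg$ is holomorphic.
\end{proof}

\begin{lemma}\label{stratum}
Suppose that $f\ge2$, and that $g$ has weight $(k,l)$ with $k_v$ small and $k_{j+1}=p+1$. If $\Ha_j$ divides $\Theta_{j+1}g$, then it divides $g$.
\end{lemma}
\begin{proof}
Diamond and Kassaei \cite{DK2} determined the cone spanned by the weights of non-zero forms on $Z_j$. Its factor at $v$ is generated by $\pm(e_j+pe_{j+1})$, together with $-e_{j+1}$ if $f=2$, and together with
\[
p^3e_{j+2}-e_{j-1},\qquad -p^2e_{j+1}-e_{j-1},\qquad h_a\quad(a\ne j-1,j,j+1)
\]
if $f\ge3$. So $\ell(k)=\sum_{a=1}^{f-1}k_{j+1+a}p^{-a}-k_{j+1}p^{-f}$ is non-negative on this cone.

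Suppose that $g|_{Z_j}\neq0$, and write it as $\Ha_{j+1}^cg'$ with $c$ maximal. Then $\Theta_{j+1}g'=0$. Hence $p$ divides the $(j+1)$th weight $p+1+c$ of $g'$, so $c\ge p-1$. Since $\ell(h_{j+1})>1$, we get $\ell(k-ch_{j+1})<\frac{p+1}{p-1}-(p-1)\le0$, a contradiction.
\end{proof}

\subsection{Eigenforms}\label{eigen}
We call $l_v$ \emph{ordinary} if $\rho_v$ contains the reduction of a crystalline character with Hodge--Tate weights $l_v$.

If $\rho$ is geometrically modular of a proper weight $(k,l)$, then it arises from a stabilised eigenform of that weight, and one level serves for any finite set of weights. The $q$-expansion is determined by $\rho$, $l$, the level, and the eigenvalues $a_v$ of $T_v$ for $v\mid p$, taken after a fixed twist to $l=0$. If $a_v\ne0$, then $l_v$ is ordinary and the subcharacter determines $a_v$. These statements are proved in \cite[Sections 10.5--10.7]{DS} for regular $k$. Regularity is used to define $T_v$. By \cite{D2} this operator exists in every proper weight, with the same effect on $q$-expansions, so the same arguments apply. From now on, an \emph{eigenform} means such a form.

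For an eigenform $g$ with $l=0$ and a place $w\mid p$, the \emph{depletion}
\[
g^{[w]}=g\prod_{\tau\in\Sigma_w}\Ha_\tau^{k_\tau}-a_w\Phi_wg
\]
is an eigenform with $a_w=0$. Its other eigenvalues, and its weight outside $w$, are those of $g$.

\begin{lemma}\label{match}
Let $g_1,g_2$ be eigenforms of the same weight $(k,l)$, both with $a_v=0$, and suppose that $k_w$ is small for all $w\ne v$. If $j\in\Sigma_v$ and $\Ha_j$ divides $g_2$, then it divides $g_1$.
\end{lemma}
\begin{proof}
Take $l=0$, and let $w\ne v$. Suppose first that $k_w\in\sum\Z h_\tau$. We claim that $g_1$ and $g_2$ have the same $a_w$.

Say $a_w\ne0$ for one of them. Deplete it at all other places, and let $k^*$ be the minimal weight of the result. Then $k^*$ is positive, and $\lambda_\tau(k^*)$ is a positive integer for $\tau\in\Sigma_w$. By the formula for depletion, the fully depleted form has minimal weight $k^*+\sum k_\tau^*h_\tau$ at $w$, on which each $\lambda_\tau$ is at least $p$. As $\lambda_\tau(k_w)\le\frac{p+1}{p-1}<p$, the other form cannot have $a_w=0$. Finally, $\det\rho_w$ is ramified, so $\rho_w$ has only one unramified constituent. This proves the claim.

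Now suppose that $k_w\notin\sum\Z h_\tau$. We claim that depletion at $w$ does not affect divisibility by $\Ha_j$. It clearly preserves divisibility. Conversely, suppose that $g^{[w]}$ vanishes on $Z_j$ and $g$ does not. For $i\in\Sigma_w$, let $n_i$ be the exact power of $\Ha_i$ dividing $g|_{Z_j}$. Comparing the two terms of $g^{[w]}$ gives $n_{i+1}+k_{i+1}=pn_i$. Thus $k_w=\sum n_ih_i$, a contradiction.

After depletion at the places of the second kind, $g_1$ and $g_2$ are equal. The lemma follows.
\end{proof}

\subsection{Algebraic modularity}
We use the following known results.

\begin{theorem}\label{known}
Let $k$ be regular. In (2) and (3), assume Hypothesis \ref{hyp}(i).
\begin{enumerate}
\item Suppose that $\bar\rho:G_K\to\GL_2(\Fpb)$ has a crystalline lift of a small regular weight $(k',l')$, and that $V_{k',l'}$ is a constituent of $V_{k,l}$. Then $\bar\rho$ has a crystalline lift of weight $(k,l)$.
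\item If $\rho$ is algebraically modular of weight $(k,l)$, then each $\rho_v$ has a crystalline lift of weight $(k_v,l_v)$.
\item If $k$ is small and each $\rho_v$ has such a lift, then $\rho$ is geometrically modular of weight $(k,l)$.
\end{enumerate}
\end{theorem}
\begin{proof}
In (1), the Breuil--M\'ezard multiplicity of the Serre weight attached to $(k',l')$ is positive by \cite[Theorem A]{GLS}. The Breuil--M\'ezard formula holds for every Hodge type all of whose lifts are potentially diagonalisable \cite[Section 4.5]{GK}. If there were no lift of weight $(k,l)$, it would apply vacuously and give a contradiction.

By \cite{GK} and \cite{GLS}, $\rho$ is algebraically modular of a small regular weight exactly when it has local crystalline lifts of that weight. So (2) follows from (1), and (3) follows from \cite[Theorem 6.5.5]{DS2}.
\end{proof}

We say that $\rho$ \emph{has weight $(k,l)$ at $v$} if it is geometrically modular of some weight with these components at $v$.

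\begin{proposition}\label{deep}
Assume Hypothesis \ref{hyp}, and suppose that $\rho$ has weight $(k,l)$ at $v$, with $k\in\Xi_{\min}$.
\begin{enumerate}
\item $\rho_v$ has a crystalline lift of weight $(k+(p-1)\one,l)$.
\item Suppose that $1\le k_j\le p^2+p+1$ for all $j$, that $k_1\ge p-1$, and that $k_2\ge3$ if $k_1=2$. Then $\rho_v$ has a crystalline lift of a weight $(k^+,l)$ with $\lambda_0(k^+)=\lambda_0(k)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $m_j(k)=pk_j-k_{j+1}$. Multiplying by a power of $\prod_{\tau\notin\Sigma_v}\Ha_\tau$, we can make the $m_\tau$ as large as we like outside $v$.

Suppose that $p\le5$. Then (1) follows from Hypothesis \ref{hyp}(ii) and Theorem \ref{known}(2). For (2) we use Wiersema's weight $k^+=k+\sum_{j\in M}h_j$, where $j\in M$ if $(k_{j+1},k_{j+2},\dots)$ begins with a possibly empty string of $2$'s followed by a $1$. It is regular \cite[Section 3.1]{W}. It lies in $\Xi_{\min}$, because $k^+_{j+1}\le p+2$ for $j\in M$ and $m_j(k^+)\ge m_j(k)$ for $j\notin M$. Since $0\notin M$, we are done. From now on let $p\ge7$.

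\emph{Step 1: a vanishing theorem.} Let $X$ be a smooth projective toroidal compactification of the mod $p$ Hilbert modular variety, with boundary $\partial$. Write $\omega^k$ for any automorphic line bundle of weight $k$; any two differ by a torsion bundle. S.~Yang \cite[proof of Theorem 4.10]{YS} deduces algebraic from geometric modularity in a regular weight from the vanishing
\begin{equation}\label{van}
H^1(X,\omega^k(-\partial))=0,
\end{equation}
by lifting a twist of the eigenform to characteristic zero. We check that \eqref{van} holds if all $m_\tau(k)\ge2p-1$, with no condition on $[F:\Q]$.

The pair $(X,\partial)$ lifts to characteristic zero, and $\Omega^1(\log\partial)$ is a sum of line bundles. So each exterior power of $\Omega^1(\log\partial)$ splits off the corresponding tensor power. The argument of Deligne and Illusie \cite{DI} then decomposes the whole logarithmic de Rham complex (compare \cite{AS}). With \cite[Lemma 3.3]{Hara}, this gives
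\[
\sum_{a+b=n}h^b(\Omega^a(\log\partial)\otimes L)\le\sum_{a+b=n}h^b(\Omega^a(\log\partial)\otimes L^p(B))
\]
for any line bundle $L$ and any $0\le B\le(p-1)\partial$.

By D.~Yang's criterion \cite{YD}, a power of $\omega^{k-2\cdot\one}$ comes from an ample bundle on the minimal compactification. So $\omega^{p^s(k-2\cdot\one)}(-B)$ is ample for some $s$ and some $0\le B\le(p^s-1)\partial$. Iterating the inequality from $L=\omega^{2\cdot\one-k}$, we reach arbitrarily negative powers of this ample bundle. Hence $H^b(X,\omega^{2\cdot\one-k})=0$ for $b<\dim X$, and Serre duality gives \eqref{van}. As $(p-1)^2\ge2p-1$, part (1) follows.

\emph{Step 2: the choice of $k^+$.} Write $m_j=m_j(k)\ge0$. For $k^+=k+\sum n_jh_j$ we have
\[
m_j(k^+)=m_j+p^2n_{j-1}-2pn_j+n_{j+1}.
\]
We look for $n_j\ge0$ with $n_0=0$ and all $m_j(k^+)\ge2p-1$. If $f=1$, take $k^+=k$. If $f\ge2$ and $m_1\ge4p-1$, take $n_j=1$ for $j\ne0$. If $f\ge3$ and $m_1\le4p-2$, take $n_1=0$, $n_2=\max(1,2p-1-m_1)$, and $n_j=1$ for $3\le j<f$. Only $j=2$ needs checking. There $m_1+2n_2\le4p$ and $k_1\ge6$ give
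\[
m_2(k^+)\ge p(pk_1-m_1-2n_2)-k_3\ge p^2-p-1 .
\]

In the remaining case $f=2$ and $m_1\le4p-2$, and we prove \eqref{van} for $k^+=k$. Step 1 applies to $k-h_1$, since $m_1(k-h_1)\ge2p$ and
\[
m_0(k-h_1)=(p^2-1)k_1-pm_1-p^2-1\ge 2p-1.
\]
So it suffices to show that $H^1(Z_1,\omega^k)=0$. By \cite[Theorem 5.2]{TX}, $Z_1$ is a $\PP^1$-bundle over a projective variety $Z'$, and $\omega^k$ has degree $m_1\ge0$ on the fibres. The bundle $\bigotimes_{\tau\notin\Sigma_v}\omega_\tau$ descends to $Z'$. It is ample on $Z_0\cap Z_1$, where $\omega_0$ and $\omega_1$ are torsion. So the surjection $Z_0\cap Z_1\to Z'$ is finite, and the bundle is ample on $Z'$. Serre vanishing applies once we multiply by a large and sufficiently divisible power of $\prod_{\tau\notin\Sigma_v}\Ha_\tau$.
\end{proof}

\section{Wach systems}\label{sec:wach}
In this section and the next, $\bar\rho:G_K\to\GL_2(\Fpb)$ is any continuous representation.

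\subsection{Lattices and paths}
Give $\Z_p[[X]]$ its usual actions of $\varphi$ and $\Z_p^\times$, and let $\gamma$ be the action of $1+p$. Put
\[
E=\sum_{a\in\F_p}(1+X)^{[a]},\qquad t=E-p=\frac{X^{p-1}}{(p-2)!}+\cdots,\qquad \nabla=\frac{\gamma-1}{t}.
\]
The ring of $\F_p^\times$-invariants is $S=\Z_p[[t]]$. Up to units, $E$ is $\varphi(X)/X$ and $\varphi(t)$ is $tE^{p-1}$. We have $\nabla S\subset ES$ and $\gamma(E)/E\equiv1+p\bmod E$. Modulo $p$ we have $\varphi(t)=t^p$ and
\begin{equation}\label{gammat}
(\gamma-1)t^{-1}=1-t+O(t^2).
\end{equation}
Indeed, the constant term comes from $\gamma(X)=X+X^p+X^{p+1}$. The form $\eta=X^{-p}\,dX/(1+X)$ is $\gamma$-invariant modulo $X^{p^2-2p}$, so $((\gamma-1)t^{-1})\eta$ has residue zero. The residue of $t^i\eta$ is $1$ for $i=0,1$ and $0$ for $i\ge2$, which gives the next term.

The $\F_p^\times$-invariants of the $(\varphi,\Gamma)$-module of $\bar\rho$ form a product of two-dimensional $\Fpb((t))$-spaces $D_j$, with an action of $\gamma$ and with $\varphi^*D_{j-1}=D_j$. We let $D_j$ be the $\tau_{j+1}$-component.

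By Berger \cite[Section III.4]{Ber}, a crystalline lift of weight $(k,0)$ over a ring of integers $\cO$ amounts to a \emph{Wach module} whose reduction is a lattice in $\prod D_j$. This is a family of free $S\otimes\cO$-modules $M_j$ of rank two, with a semilinear $\gamma$ which is trivial modulo $t$, and with equivariant injections $\varphi^*M_{j-1}\to M_j$. The $j$th cokernel must be killed by a power of $E$, and be cyclic of length $r_j$ after inverting $p$.

Put $A=\Fpb[[t]]$. An $A$-lattice $N\subset D_j$ is \emph{admissible} if $\nabla N\subset N$. Then $\nabla$ induces a linear operator $\theta$ on $N/tN$, whose eigenvalues we call the eigenvalues of $N$. We say that $N$ is \emph{neutral} if one of them is $0$, and \emph{nilpotent} if both are. The following facts are immediate.
\begin{itemize}
\item Sums of admissible, or of nilpotent, lattices have the same property.
\item Passing from $N$ to $t^{-1}N$ adds $1$ to both eigenvalues, and $\varphi^*N$ has $\theta=0$.
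\item The admissible lattices containing $N$ with colength one are the $N+At^{-1}x$, with $x$ an eigenvector modulo $t$. This step adds $1$ to the eigenvalue of $x$ and keeps the other one. Dually, the preimage in $N$ of an eigenline keeps that eigenvalue and lowers the other by $1$. Nested admissible lattices are joined by such steps.
\item If $N\subset N'$ are admissible and $N\not\subset tN'$, then they share an eigenvalue.
\end{itemize}
A \emph{path} is a chain $N^0\subset N^1\subset\cdots$ of neutral lattices, with steps of colength one and with $N^0$ nilpotent.

\begin{lemma}\label{paths}
\begin{enumerate}
\item A nilpotent lattice $Z$ is joined by a path to any neutral lattice $N\supset Z$.
\item In a path, $N^s$ has eigenvalues $0$ and $s$, and $\theta$ kills $N^{s-1}/tN^s$. If $p\nmid s$, then $N^s$ determines $N^{s+1}$. If $p\mid s$, $s>0$ and $\theta\ne0$ on $N^s$, then $N^{s+i}=t^{-i}N^{s-i}$ for $i\le p$.
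\item Let $P$ be admissible. Paths of length $p$ from $\varphi^*P$ correspond to lines $\langle x\rangle\subset P/tP$, with $N^s=\varphi^*P+At^{-s}\varphi(x)$ for $s<p$. We have $\theta=0$ on $N^p$ if and only if $\langle x\rangle$ is an eigenline, and then $N^p=\varphi^*(P+At^{-1}x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $Z\ne N$, then the image of $Z$ in $N/tN$ lies in a line killed by $\theta$. Replace $N$ by the preimage of this line, and repeat.

(2) To remain neutral, the step from $N^s$ must raise the eigenvalue $s$. This gives the first two assertions. In the last case there is only one eigenline, so the next $p$ steps are unique, and the stated lattices do form a path.

(3) The stated lattices form a path, and the first step determines the rest. Complete $x$ to a basis $x_0,x$ of $P$. Let $b$ be the coefficient of $x_0$ in $\theta x$, and put $y_0=\varphi(x_0)$. Then $N^p$ has a basis $y_0$, $y=t^{-p}\varphi(x)+ct^{-1}y_0$, with $c\in\Fpb$. By \eqref{gammat},
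\[
(\gamma-1)y_0\equiv0,\qquad(\gamma-1)y\equiv(b+c-ct)y_0\pmod{t^2N^p}.
\]
Hence $c=-b$, and $\theta=0$ exactly when $b=0$.
\end{proof}

\begin{definition}
A \emph{Wach system} of weight $(k,l)$ is a family of admissible lattices $N_j\subset D_j$ such that $l_j$ is an eigenvalue of $N_j$, and $N_j$ contains $t^{-l_j}\varphi^*N_{j-1}$ with colength $k_j-1$.
\end{definition}

Twisting by the reduction of a crystalline character shifts $l$, so in proofs we usually take $l=0$.

\begin{lemma}\label{reduce}
A crystalline lift of weight $(k,l)$ gives a Wach system of weight $(k,l)$.
\end{lemma}
\begin{proof}
Reduce the Wach module. The operator $\nabla$ on $M_j/EM_j$ kills the image of $\varphi^*M_{j-1}$, which is non-zero. So its determinant vanishes, and the reduction is neutral.
\end{proof}

\subsection{The least weight}
For $x\in D_j$ put $\nu(x)=\lim p^{-n}\operatorname{val}(\varphi^nx)$, where $\operatorname{val}$ is the $t$-adic valuation defined by any fixed lattices. This is a valuation at bounded distance from $\operatorname{val}$, and $\nu(\varphi x)=p\nu(x)$. Let $\nu(N)$ be its minimum on a lattice $N$. The same construction on $\wedge^2D_j$ defines $\deg N=\nu(\wedge^2N)$, and $\nu(x\wedge y)\ge\nu(x)+\nu(y)$. A Wach system satisfies
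\begin{equation}\label{deg}
\nu(N_j)\ge\lambda_j(l),\qquad\deg N_j=\lambda_j(k-\one+2l).
\end{equation}

Since $\bar\rho$ has some crystalline lift, admissible lattices exist and their eigenvalues lie in $\F_p$. Let $\Lambda_j$ be the largest admissible lattice with $\nu\ge\lambda_j(l)$. Write its eigenvalues as $l_j+\alpha_j$ and $l_j+\beta_j$, with $0\le\alpha_j\le\beta_j\le p-1$. Put
\[
\delta_j=\deg\Lambda_j+\alpha_j,\qquad \kappa_j=1+p\delta_{j-1}-\delta_j-2l_j .
\]
We write $\kappa=\kappa(\bar\rho,l)$.

\begin{proposition}\label{least}
There is a Wach system of weight $(k,l)$ if and only if $k$ is positive and $k\ge_{\Ha}\kappa$. Moreover, $\kappa$ itself is positive.
\end{proposition}
\begin{proof}
Take $l=0$. A step of colength one lowers one eigenvalue by $1$. So the least colength of a neutral sublattice of $\Lambda_j$ is $\alpha_j$, and that of a nilpotent one is $\alpha_j+\beta_j$. With \eqref{deg}, this shows that the condition is necessary.

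Choose neutral $N_j\subset\Lambda_j$ of colength $\alpha_j$. Then $N_j$ contains a nilpotent lattice with colength $\beta_j$, which must be the largest nilpotent lattice in $\Lambda_j$. It therefore contains $\varphi^*N_{j-1}$, and $(N_j)$ is a system of weight $\kappa$.

Finally, let $(N_j)$ have weight $k'$, and let $k=k'+\sum n_jh_j\neq k'$ be positive, with all $n_j\ge0$. If $n_j>0$ and $k'_j\ge2$ for some $j$, replace $N_j$ by its predecessor on a path from $\varphi^*N_{j-1}$. This gives weight $k'+h_j$. If there is no such $j$, then positivity of $k$ forces all $n_j>0$ and $k'=\one$. In that case the preimages of a $\varphi$-stable family of lines in the $N_j/tN_j$ give weight $k'+\sum h_j$. We conclude by induction.
\end{proof}

\begin{lemma}\label{optimal}
\begin{enumerate}
\item We have $\kappa\in\Xi_{\min}$, $\kappa_j\le p^2+p$ and $\kappa_j\equiv\beta_j+1\bmod p$.
\item If $l$ is ordinary, then $\kappa$ is small.
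\item Let $l=0$, and let $(N_j)$ have weight $\kappa$. The variety of paths of length $\kappa_j-1$ from $\varphi^*N_{j-1}$ has dimension at most one at any path ending in $N_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $l=0$, and let $(N^s)$ be a path from $\varphi^*N_{j-1}$ to $N_j$. Its length is $pc+\beta_j$ for some $c\ge0$. For $1\le i<c$ we have
\begin{equation}\label{noback}
N^{p(i+1)}\ne t^{-p}N^{p(i-1)}.
\end{equation}
Otherwise $t^{-1}N_{j-1}\subset\Lambda_{j-1}$, and $\Lambda_{j-1}$ would contain a neutral lattice larger than $N_{j-1}$.

By Lemma \ref{paths}, it follows that $N^{pi}=\varphi^*P_i$ for $0\le i<c$, with $P_i$ admissible and $N_{j-1}\subset P_i\subset\Lambda_{j-1}$. Thus $c\le\alpha_{j-1}+1$. Moreover, $\theta$ is not scalar on any of these $P_i$. For $i<\alpha_{j-1}$, the eigenvalues $i$ and $\beta_{j-1}$ are distinct. For $P_i=\Lambda_{j-1}$, a scalar $\theta$ would give a larger admissible lattice with $\nu\ge0$, by Lemma \ref{paths}(3).

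(1) Only the inequality $\kappa_j\le p\kappa_{j-1}$ remains. As $\kappa_j\le p(c+1)$, it holds unless $\kappa_{j-1}-1=\alpha_{j-1}=\beta_{j-1}$. In that case $\Lambda_{j-1}=t^{-\alpha_{j-1}}\varphi^*N_{j-2}$ has scalar $\theta$. So $c\le\alpha_{j-1}$, and the inequality holds again.

(2) An unramified subcharacter gives $\gamma$-fixed vectors with $\nu=0$, so $\nu(\Lambda_j)=0$ for all $j$. Then $\varphi^*\Lambda_{j-1}\not\subset t\Lambda_j$, so $\alpha_j=0$ and $N_j=\Lambda_j$. Suppose that $\kappa_j>p+1$. Maximality of $\Lambda_{j-1}$ gives $\theta\neq0$ on $N^p$. Hence $N^{p+1}\supset t^{-1}\varphi^*\Lambda_{j-1}$, which has $\nu=-1$, a contradiction.

(3) This is clear if $c=0$. Otherwise, \eqref{noback} is an open condition, so nearby paths also have $\theta=0$ on $N^{pi}$ for $i<c$. Each $P_i$ has finitely many eigenlines, so nearby paths agree with ours up to $N^{p(c-1)}$. The next step is a point of $\PP^1$. Outside finitely many points it determines the rest of the path. Over each of those points, the remaining choices form at most a $\PP^1$.
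\end{proof}

Call $j$ \emph{critical} for $l$ if $\beta_j=p-1$, or if $\Lambda_j$ changes when $l$ is replaced by $l-e_j$.

\begin{lemma}\label{critical}
\begin{enumerate}
\item If $j$ is critical, then $\beta_j\ge p-2$. If moreover $\beta_j=p-2$ and $f\ge2$, then $\beta_{j+1}=p-1$.
\item If $j$ is not critical, then replacing $l$ by $l-e_j$ adds $1$ to $\beta_j$ and to $\delta_j$. If $f\ge2$, it does not change $\delta_{j-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $l=0$. If $Z\subset D_i$ has $\theta=0$ and $-m\le\nu(Z)<1-m$, then $t^mZ$ lies in $\Lambda_i$ but not in $t\Lambda_i$. So $-m$ is an eigenvalue of $\Lambda_i$.

Now $\Lambda_j$ changes exactly when some admissible $N\subset D_j$ has $-\frac1{q-1}\le\nu(N)<0$. Taking $Z=\varphi^{f*}N$ and $Z=\varphi^*N$ gives (1).

The first part of (2) is clear. If $\Lambda_{j-1}$ changes to $P$, then $-1-\frac1{q-1}\le\nu(\varphi^*P)<0$. Either $\nu(\varphi^*P)\ge-1$, so that $\beta_j=p-1$, or $N=t\varphi^*P$ is as above. In both cases $j$ is critical.
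\end{proof}

\subsection{Reduction to small weights}
The next lemma undoes the moves on the Galois side. For small weights, related operations appear in \cite{BBH}.

\begin{lemma}\label{greedy}
Let $(N_i)$ be a Wach system of weight $(k,l)$, with $k_{j+1}>p+1$. Changing at most $N_j$, we can obtain a system of a weight $(k',l')$ which is taken to $(k,l)$ by $H_j$, $\Theta_j$ or $R_{j+1}$, and such that $k'_i=1$ only if $k_i=1$.
\end{lemma}
\begin{proof}
Take $l=0$, write $r_{j+1}=p+b$, and choose a path $(N^s)$ from $\varphi^*N_j$ to $N_{j+1}$. If $\theta\ne0$ on $N^p$ and $b<p$, then $N_{j+1}=t^{-b}N^{p-b}$. So the same lattices form a system of weight $R_{j+1}^{-1}(k,l)$.

Otherwise there is an admissible $P\supset N_j$, of colength one, with $\varphi^*P\subset N_{j+1}$. This is Lemma \ref{paths}(3) if $\theta=0$ on $N^p$, and in the other case $N^{2p}=\varphi^*(t^{-1}N_j)$. Replace $N_j$ by $P$. If $P$ is neutral, the new weight is $H_j^{-1}(k,l)$. If not, then $N_j$ has distinct eigenvalues and $tP/tN_j=\ker\theta$. So $tP$ contains every nilpotent sublattice of $N_j$, and the new weight is $\Theta_j^{-1}(k,l)$.

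We are done unless this last weight has $j$th entry $1$, in which case $\theta=0$ on $tP$. Suppose that $f\ge2$, and let $x\in P$ be the initial direction of a path from $\varphi^*P$ to $N_{j+1}$.
\begin{itemize}
\item If $b<p$, use $tP+Ax$ in place of $N_j$. By Lemma \ref{paths}(3), this gives weight $R_{j+1}^{-1}(k,l)$.
\item If $b\ge p$, then $N_{j+1}\supset\varphi^*(P+At^{-1}x)$. Use the end of the path of length two from $tP$ in the direction $tx$. This gives weight $H_j^{-1}(k,l)$.
\end{itemize}
If $f=1$, then $b=1$ and $tP=\varphi^*P$. Use $tP+Ax$, with $x$ an eigenvector of $t^{-1}\varphi$ on $P/tP$. This gives weight $R_j^{-1}(k,l)$.
\end{proof}

Each application lowers $\sum k_i$, so we eventually reach a small weight. Suppose that $k$ satisfies Definition \ref{moderate}(b). Then $k_{j+1}>p+1$ forces $k_j\ge2$, and the inverse moves do not increase the sums in (b). So in this case \emph{all the weights in the process have their $1$'s in the same positions}.

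\section{Crystalline lifts}\label{sec:lifts}

\begin{theorem}\label{lift}
Suppose that $\bar\rho$ has a Wach system of weight $(k,l)$, and that $k$ is moderate or $k=\kappa(\bar\rho,l)$. Then $\bar\rho$ has a crystalline lift of weight $(k,l)$.
\end{theorem}

In particular, the weights of the crystalline lifts of $\bar\rho$ with given $l$ have a least element for $\le_{\Ha}$. The proof occupies the rest of this section. We take $l=0$, and let $d$ be the number of $j$ with $r_j>0$.

\subsection{A lemma on characters}
Let $[u]$ be the character of $\Sym^{u-1}$ for the algebraic group $\SL_2$, and let $[u]^{(a)}$ be its $a$th Frobenius twist. Put $\chi_k=\prod[r_j]^{(f-j)}$, the product being over $1\le j\le f$ with $r_j>0$. The $\chi_{k'}$, for small $k'$ with a given set of $1$'s, are distinct irreducible characters in characteristic $p$.

\begin{lemma}\label{char}
Let $k$ be moderate. Suppose that $(k,l)$ is obtained from a small weight $(k',l')$ by moves which do not change the set of $1$'s.
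\begin{enumerate}
\item If $k_1=1$, then $\chi_{k'}$ occurs in $\chi_k$.
\item If $k$ is regular, then $V_{k',l'}$ is a constituent of $V_{k,l}$, or $k'=2\cdot\one$ and $V_{(p+1)\one,l'}$ is a constituent.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $b_j=k'_j-1$. Where $k_j=1$, reset $r_j=b_j=1$. For $u\ge1$ we have $[u]=\sum[b][c]^{(1)}$, summed over $1\le b\le p$ and $c\ge1$ with $|u-pc|=p-b$. Apply this formula and the Clebsch--Gordan rule alternately, for $j=f,\dots,1$. We see that $\chi_{k'}[c_1]^{(f)}$ occurs in $\chi_k[c_1]$ provided that there are positive integers $u_j,c_j$, for $j\in\Z/f\Z$, with
\begin{gather}
|u_j-pc_j|=p-b_j,\qquad u_j+r_j+c_{j+1}\text{ odd},\qquad |u_j-r_j|<c_{j+1},\label{I}\\
c_{j+1}<u_j+r_j.\label{II}
\end{gather}

We first solve \eqref{I}. For $k=k'$, take $u_j=b_j$ and $c_j=1$. After a move $H_j$ or $\Theta_j$, add $1$ to $c_{j+1}$ and $p$ to $u_{j+1}$. A move $R_j$ reflects $r_j$ upwards in $p$. If $u_j\ge p$, change nothing. If $u_j<p$, then $c_j=1$, and we replace $u_j$ by $2p-u_j$.

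Suppose that \eqref{II} fails at $j$. Then $c_{j+1}\ge u_j+r_j+1$, and necessarily $f\ge2$. Put $w=p(c_{j+1}-1)$. By Definition \ref{moderate}(a),
\[
u_{j+1}>w\ge p(r_j+1)\ge r_{j+1}.
\]
Replace $u_{j+1}$ by $2w-u_{j+1}$, and $c_{j+1}$ by $c_{j+1}-2$. This does not increase $|u_{j+1}-r_{j+1}|$, and $|u_j-r_j|\le u_j+r_j-2$, so \eqref{I} still holds. Since $\sum c_j$ decreases, we eventually satisfy \eqref{II} as well. In the final solution,
\begin{equation}\label{parity}
c_1-1\equiv\lambda_0(k+2l-k'-2l')\pmod 2 .
\end{equation}
If $k_1=1$, then $c_1=1$ throughout, which proves (1).

For (2), let $B=\Z[\Delta]/(\Delta^{q-1}-1)$. We regard characters of $\GL_2$ as elements of $B[x]$, where $x$ is the standard character and $\Delta$ is the determinant. The Grothendieck ring of $\GL_2(\F_q)$ is $B[x]/(x-x^{(f)})$. The ring $B[x]$ is free over $B[x^{(f)}]$ on the $V_{k'',l'}$ with $k''$ small and regular.

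For $V\in B[x]$, define a $B$-linear operator $\Psi_V$ on $B[x]$ by letting $\Psi_V(y)^{(f)}$ be the coefficient of $V_{k',l'}$ in $Vy$. It divides degrees by $q$, up to a constant, so its trace in the basis $[c]$ is a finite sum. We have $\Psi_{xV}=\Psi_V\circ x$ and $\Psi_{x^{(f)}V}=x\circ\Psi_V$. Hence the trace depends only on the class of $V$ in the Grothendieck ring.

Let $T(V)$ be the coefficient of $\Delta^0$ in the trace. For irreducible $V$, comparison of highest weights shows that only $c=1$ contributes, except that $c=2$ does when $k'=2\cdot\one$ and $V$ has dimension $q$. So $T(V)\neq0$ only for the representations named in (2). For $V=V_{k,l}$, all diagonal entries have non-negative coefficients. Our solution contributes a power of $\Delta$ to the entry at $c_1$, and total degrees together with \eqref{parity} show that this power is $\Delta^0$. Thus $T(V_{k,l})>0$.
\end{proof}

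\subsection{Towers}
Let the given system $(N_j)$ be defined over a finite field $\F$, and put $\cO=W(\F)$. Fix $n>\max(1,r_1,\dots,r_f)$. Let $\cG$ be the affine space over $\cO$ of matrices $G=1+G_1t+\dots+G_{n-1}t^{n-1}$. A point $G\in\cG(R)$ defines a semilinear $\gamma$ on $M_0=(S\otimes R)^2$. A \emph{tower} over $G$ consists of chains
\[
\varphi^*M_{j-1}=M_j^0\subset M_j^1\subset\dots\subset M_j^{r_j}=M_j\qquad(1\le j\le f),
\]
where $M_j^{s+1}/M_j^s$ is a line subbundle of $E^{-1}M_j^s/M_j^s$, and
\begin{equation}\label{tower}
\nabla M_j^s\subset EM_j^{s+1}.
\end{equation}
This condition implies that $\nabla$ preserves $M_j^{s+1}$. Over a field of characteristic $p$, it says that the chains are paths.

Towers form a projective $\cG$-scheme $\cY$, which we build one step at a time. For $s=0$, condition \eqref{tower} is automatic, and we get a $\PP^1$-bundle. For $s>0$, the operator $\nabla$ on $M_j^s/E$ kills the image of $M_j^{s-1}$. So \eqref{tower} is locally one equation in a $\PP^1$-bundle. Hence $\cY$ has dimension at least $1+\dim\cG+d$ at each closed point of its special fibre.

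Taking determinants shows that $\nabla$ acts on $M_j^s/M_j^{s-1}$ by $(1-(1+p)^{-s})/p$, a unit multiple of $s$. So wherever $s$ is invertible, the line is unique and is complementary to the image of $M_j^{s-1}$. Thus $\cY[1/p]$ is a $d$-fold iterated $\PP^1$-bundle over $\cG[1/p]$, on which each $M_j/M_j^0$ is cyclic. If $k$ is small, the same holds for $\cY$ over $\cG$.

Put $Q=\prod_j\varphi^{f-j}(E)^{r_j}$. Let $\Gr$ be the projective scheme of $S$-stable subbundles of $(Q^{-1}S/S)^2$. Sending a tower to $M_f\supset\varphi^{f*}M_0$ defines $\pi:\cY\to\Gr$. In characteristic zero the $\varphi^a(E)$ are coprime, so $M_f$ determines the tower. Therefore the closure $\cT\subset\cG\times\Gr$ of the image of $\cY[1/p]$ is integral, of dimension $1+\dim\cG+d$.

We will use the following estimate in characteristic $p$.
\begin{equation}\label{estimate}
\parbox{0.85\textwidth}{If two matrices $G$ agree modulo $t^i$, where $i>\lambda_0(r)$, then they have the same towers, and the resulting actions on $M_f$ agree modulo $t^{i+1}$.}
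\end{equation}
To see this, put $i_0=i$ and $i_j=pi_{j-1}-r_j$. Then $i_j-\lambda_j(r)=p^j(i-\lambda_0(r))>0$, so $i_j\ge1$ and $i_f>i$. The two actions agree on $M_j^s$ modulo $t^{i_j+r_j-s}$, and this exponent is at least $2$ for $s<r_j$.

In particular, if $\lambda_0(r)<1$, then $\cY_\F=\cG_\F\times Y$ for a projective $\F$-scheme $Y$. A basis of $N_0=N_f$ determines a point $(\bar G,\bar x)\in(\cG\times\Gr)(\F)$, where $\bar G$ is the truncated matrix of $\gamma$ and $\bar x$ is $N_f\supset\varphi^{f*}N_0$.

\begin{proposition}\label{close}
A crystalline lift of weight $(k,0)$ exists in each of the following cases.
\begin{enumerate}
\item $\lambda_0(r)<1$, the dimension of $\pi(Y)$ at $\bar x$ is at most $d$, and $(\bar G,\bar x)\in\cT$.
\item $k$ is small.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Lift the basis of $N_f$ to a basis of $M_f$ over the completion of $\Gr$ at $\bar x$. Over the completed local ring of $\cT$ at $(\bar G,\bar x)$, let $G'\equiv1\bmod t$ be the matrix of $\gamma$ in this basis. Let $B$ be the quotient by the $\dim\cG$ equations $G'\equiv G\bmod t^n$. These hold at the closed point by \eqref{estimate}, so $\dim B\ge d+1$.

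Modulo $p$, we can force $M_f$ to equal $\bar x$ by imposing $d$ further equations and passing to the reduced quotient. Then $G=\bar G$, by repeated use of \eqref{estimate}. Thus $\dim B/p\le d$, and $B$ has a point in the integers $\cO'$ of a finite extension of $\Q_p$. By properness, this point comes from a tower over $\cO'$, after enlarging $\cO'$ if necessary.

We finish by successive approximation, as in \cite{BLZ}. Let $\Phi$ be the matrix of $\varphi^{f*}M_0\to M_f$, so that $G'=\Phi\varphi^f(G)\gamma(\Phi)^{-1}$. Up to a unit,
\[
\varphi^j(t^n)=t^n\bigl(E\,\varphi(E)\cdots\varphi^{j-1}(E)\bigr)^{(p-1)n}.
\]
So changing $G$ by a multiple of $t^n$ does not affect \eqref{tower}, and $G\mapsto G'$ is a $(p,t)$-adic contraction of $G+t^nM_2(\cO'[[t]])$. Take its fixed point, and identify $M_f$ with $M_0$. This gives a Wach module of weight $(k,0)$. Its reduction has the same $\varphi^f$ as $N_0$, and the same $\gamma$ by \eqref{estimate}. So it lifts $\bar\rho$.

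(2) Argue in the same way with $\cY\times\GL_2$ in place of $\cT$, where the second factor changes the basis of $M_f$. Now $\dim B\ge d+5$. Since $\lambda_0(r)<2$, the towers modulo $p$ depend only on $G_1$.

Consider the variety of triples consisting of $G_1$, a tower, and a basis of $M_f/t$ in which $\theta$ has matrix $G_1$. By \eqref{estimate}, the map from $\operatorname{Spec}B/p$ to this variety has zero-dimensional closed fibre. The eigenvalues of $G_1$ are $0$ and $r_f$, so $G_1$ lies in one of finitely many conjugacy classes $C$. Each contributes dimension at most $\dim C+d+(4-\dim C)$. Hence $\dim B/p\le d+4$, and we conclude as before.
\end{proof}

\subsection{Proof of Theorem \ref{lift}}
\subsubsection*{Regular weights}
By Lemma \ref{optimal}(1), $k$ is moderate in both cases of the theorem. Lemma \ref{greedy} gives a system of a small regular weight $(k',l')$. If $k'=2\cdot\one$, there is also one of weight $((p+1)\one,l')$, by Proposition \ref{least}. Now apply Proposition \ref{close}(2), Lemma \ref{char}(2) and Theorem \ref{known}(1).

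For irregular $k$, we number the embeddings so that $r_1=0$, and check the conditions of Proposition \ref{close}(1).

\subsubsection*{The least weight}
Let $k=\kappa$. By Lemma \ref{optimal}(1),
\[
\lambda_0(r)\le\frac{p-1}{p^2}+\frac{p^2+p-1}{p^2(p-1)}<1.
\]
A point $y\in Y$ above $\bar x$ is a Wach system of weight $\kappa$ together with paths. Applying Lemma \ref{optimal}(3) successively for $j=1,\dots,f$ gives $\dim_yY\le d$. As $\pi$ is proper, $\dim_{\bar x}\pi(Y)\le d$. At $(\bar G,y)$, the scheme $\cY$ has larger dimension than its special fibre. So this point lies in the closure of $\cY[1/p]$, and $(\bar G,\bar x)\in\cT$.

\subsubsection*{Moderate weights}
Let $\lambda^*$ be the largest $\lambda_j(r)$ with $r_j=0$. Definition \ref{moderate}(b) gives $\lambda^*<1+\frac1{p-1}+\lambda^*/p$. So $\lambda^*<p$, and $\lambda_0(r)=\lambda_1(r)/p<1$. We may therefore compute $Y$ using $G=1$, which commutes with the torus $\operatorname{diag}(z,z^{-1})$.

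Apply the procedure of Lemma \ref{greedy} to a point of $Y$. It never changes $M_0$ or $M_f$, and it ends at a small weight $(k',l')$ with the same $1$'s as $k$. Let $\mathcal K$ be the set of $k'$ which arise in this way. By Lemma \ref{char}(1), $\chi_{k'}$ occurs in $\chi_k$ for every $k'\in\mathcal K$.

Let $Y_{k'}$ be the $d$-fold iterated $\PP^1$-bundle of mod $p$ towers of weight $k'$ over $G=1$. Let $C_{k'}\subset\Gr$ be the set of their endpoints, rescaled by a power of $t$ to have the same colength as in weight $k$. Then
\[
\pi(Y)\subset\bigcup_{k'\in\mathcal K}C_{k'},
\]
so $\dim\pi(Y)\le d$. Let $\cT_1\subset\Gr$ be the closure of the endpoints of the characteristic zero towers over $G=1$. Its special fibre has pure dimension $d$ and lies in $\pi(Y)$. So its cycle is $\sum_{k'\in\mathcal K}\mu_{k'}C_{k'}$, with $\mu_{k'}\ge0$.

For a torus-invariant $d$-cycle $C$, put $I(C)=\int_C\exp(c_1(\mathcal L))\in\Q[[\xi]]$. Here $\mathcal L=\det(M_f/\varphi^{f*}M_0)$, the integral is equivariant, and $\xi$ is the equivariant parameter. This invariant is additive, and is constant in flat families.

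We compute it by localisation \cite{EdG}. The characteristic zero tower variety has $2^d$ fixed points, indexed by signs $\epsilon_j$. At such a point the tangent weights are $-2\epsilon_j$, and $\mathcal L$ has weight $\sum\epsilon_jr_jp^{f-j}$. So the generic fibre of $\cT_1$ has invariant
\[
(-\xi)^{-d}\prod_{r_j>0}\sinh(r_jp^{f-j}\xi)=I_0\,\chi_k(e^\xi),\qquad I_0=(-\xi)^{-d}\prod_{r_j>0}\sinh(p^{f-j}\xi).
\]
The same calculation on $Y_{k'}$ gives $I_0\,\chi_{k'}(e^\xi)\ne0$. Hence $Y_{k'}\to C_{k'}$ is generically finite, of some degree $n_{k'}$. Comparing the two fibres of $\cT_1$, we obtain
\[
\chi_k=\sum_{k'\in\mathcal K}\frac{\mu_{k'}}{n_{k'}}\,\chi_{k'} .
\]
The $\chi_{k'}$ are linearly independent and all occur in $\chi_k$. So every $\mu_{k'}$ is positive, and $\{1\}\times\pi(Y)\subset\cT$.

Finally, $\cT_\F$ has pure dimension $\dim\cG+d$ and lies in $\cG_\F\times\pi(Y)$. It is therefore the product of $\cG_\F$ with a union of components of $\pi(Y)$. We have just seen that this union is all of $\pi(Y)$. Hence $(\bar G,\bar x)\in\cT$. \qed

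\section{Partial weight one modularity}\label{sec:global}

\begin{theorem}\label{global}
Assume Hypothesis \ref{hyp}, and let $k$ be proper. Then $\rho$ is geometrically modular of weight $(k,l)$ if and only if each $\rho_v$ has a Wach system of weight $(k_v,l_v)$. The ``if'' part uses only Hypothesis \ref{hyp}(i).
\end{theorem}

\begin{proof}
Suppose first that the systems exist. We use induction on the number of $1$'s in $k$. By Lemmas \ref{greedy} and \ref{moves}, we may assume that $k$ is small. Among small weights we use descending induction on $\sum k_\tau$. If $k$ is regular, apply Proposition \ref{close}(2) and Theorem \ref{known}(3).

Otherwise, choose $v$ and $j\in\Sigma_v$ with $k_j>k_{j+1}=1$. There is a system of the small weight $H_j(k,l)$, by Proposition \ref{least}. Also, $\theta$ is scalar on $N_{j+1}$. Replacing $N_{j+1}$ by any sublattice of colength one therefore gives a system of weight $\Theta_{j+1}(k,l)$, which has fewer $1$'s. By induction, $\rho$ arises from eigenforms $g_1$ of weight $H_j(k,l)$ and $g_2$ of weight $\Theta_{j+1}(k,l)$.

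We claim that $l_v-e_{j+1}$ is not ordinary. Take $l=0$. If it were ordinary, then $D_j$ would contain a vector with $\nu=-p^{f-1}/(q-1)\ge-3/8$. A primitive vector of $N_j$ on the same line has $\nu\ge5/8$, so $\deg N_j\ge5/8$. But $\deg N_j=\lambda_j(r)\le\frac1{p-1}$. This proves the claim.

It follows that $\Ha_jg_2$ and $\Theta_{j+1}g_1$ both have $a_v=0$. By Lemma \ref{match}, $\Ha_j$ divides $\Theta_{j+1}g_1$. By Lemma \ref{stratum} it divides $g_1$, and the quotient has weight $(k,l)$.

For the converse we work at a single place $v$, and must show that $k\ge_{\Ha}\kappa$. We may replace $k$ by the minimal weight at $v$ of an eigenform, unless that weight is $\one$. In the latter case $k\ge_{\Ha}p\cdot\one$, because $k$ is positive and $k\neq\one$, and we replace $k$ by $p\cdot\one$. So we may assume that $k\in\Xi_{\min}$ is positive and $k\ne\one$.

By Proposition \ref{deep}(1), Lemma \ref{reduce} and Proposition \ref{least}, we have $\kappa=k+\sum n_jh_j$ with integers $n_j\le1$. Suppose that some $n_i=1$; that is,
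\begin{equation}\label{bad}
\lambda_i(k-\one+2l)<\delta_i.
\end{equation}
We can choose $i$ so that $n_{i+1}\le0$ or $k_{i+1}\ge2$. Then $\kappa_{i+1}=k_{i+1}+p-n_{i+1}\ge p+1$.

As long as $i+1$ is not critical, replace $(k,l)$ by $\Theta_{i+1}(k,l)$. By Lemma \ref{critical}(2), this preserves \eqref{bad} and increases both $\beta_{i+1}$ and $\kappa_{i+1}$. When the process stops, $\beta_{i+1}\ge p-2$, and hence $\kappa_{i+1}\ge2p-1$. By Lemma \ref{optimal}(2), the new $l$ is not ordinary.

By the first half of the proof, $\rho$ has weight $(\kappa,l)$ at $v$, as well as weight $(k,l)$. The corresponding eigenforms both have $a_v=0$. So they have the same $q$-expansion after depletion at the other places. Replace $k$ by the minimal weight at $v$ of this depleted form. Then $k\in\Xi_{\min}$, $k\le_{\Ha}\kappa$, and \eqref{bad} still holds. So now $\kappa=k+\sum n_jh_j$ with $n_j\in\{0,1\}$ and $n_i=1$.

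It follows that $k_{i+1}\ge p-1$ and that all $k_j\le p^2+p+1$. If $k_{i+1}=2$, then $p=3$, $n_{i+1}=0$, $f\ge2$ and $\beta_{i+1}=1$. In that case Lemma \ref{critical}(1) gives $k_{i+2}\ge\kappa_{i+2}\ge3$. So Proposition \ref{deep}(2) applies, after renumbering so that $i=0$. It gives a crystalline lift of a weight $(k^+,l)$ with $\lambda_i(k^+)<\lambda_i(\kappa)$. This contradicts Lemma \ref{reduce} and Proposition \ref{least}.
\end{proof}

\section{Main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{main}]
In a moderate weight, Lemma \ref{reduce} and Theorem \ref{lift} show that a Wach system exists exactly when a crystalline lift does. So (1) follows from Theorem \ref{global}.

In general, Theorem \ref{global} and Proposition \ref{least} show that geometric modularity is equivalent to $k_v\ge_{\Ha}\kappa(\rho_v,l_v)$ for all $v\mid p$. By Theorem \ref{lift}, $\kappa(\rho_v,l_v)$ is the least weight of a crystalline lift. This gives (2).
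\end{proof}

The proof of sharpness is a dimension count. The introduction of \cite{KLS} makes a similar count for a weight outside the minimal cone.

\begin{proof}[Proof of Theorem \ref{sharp}]
Condition (a) holds in $\Xi_{\min}$, so (b) fails. Say $k_0=1$, that $k_1,\dots,k_m\ge2$, and that
\[
w=\sum_{a=1}^m(k_a-2)p^{m-a}\ge p^m.
\]
Subtracting multiples of $h_{m-1},\dots,h_0$ performs the carries in base $p$. We obtain $k'\le_{\Ha}k$ with $2\le k'_a\le p+1$ for $1\le a\le m$, with $k'_0=1+\lfloor w/p^m\rfloor\ge2$, and with all other entries unchanged.

By \cite[Theorems 4.8.12 and 4.8.14]{EG}, the representations with a crystalline lift of weight $(k,l)$ are the points of a closed substack of the Emerton--Gee stack, of dimension $\#\{j:k_j\ge2\}$. It is non-empty, since it contains sums of characters. The dimension is larger for $k'$. So some $\bar\rho$ has a crystalline lift of weight $(k',l)$ and none of weight $(k,l)$. By Lemma \ref{reduce} and Proposition \ref{least}, it has a Wach system of weight $(k,l)$.

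By \cite[Appendix A]{GK}, there are $F$ as in the statement and $\rho$ satisfying Hypothesis \ref{hyp}(i) such that every $\rho_v$ is an unramified twist of $\bar\rho$. By Theorem \ref{global}, this $\rho$ is geometrically modular of the given weight. So \eqref{star} fails.
\end{proof}

\end{document}
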